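\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newcommand{\RR}{\mathbb R}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\Weyl}{\mathrm{Weyl}_g}
\newcommand{\cW}{\mathcal W}
\newcommand{\cM}{\mathcal M}
\newcommand{\cD}{\mathcal D}
\newcommand{\cT}{\mathcal T}
\newcommand{\bU}{\bar U}

\title[Towers of bubbles of arbitrary height]{Towers of bubbles of arbitrary height for Yamabe-type equations and for the Br\'ezis--Nirenberg problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $(M,g)$ be a closed manifold of dimension $n\ge7$ and of positive Yamabe type, not conformally diffeomorphic to the round sphere, and let $h>0$ be smooth. We find $\ve_0>0$ such that, for every $0<\ve<\ve_0$ and every $k\ge1$, the equation
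$$\triangle_gu+(c_nS_g+\ve h)u=u^{2^*-1}$$
has a positive solution made of a tower of $k$ bubbles. No symmetry, conformal flatness or non-degeneracy is assumed, and $\ve_0$ does not depend on $k$. Each of these equations thus has infinitely many positive solutions. It also has a singular solution made of infinitely many bubbles. The towers can be placed at any stable critical set of an explicit function, which proves a conjecture of Morabito, Pistoia and Vaira. The same proof gives sign-changing towers of every height for the Br\'ezis--Nirenberg problem in every smooth bounded domain of $\RR^n$, $n\ge7$.
\end{abstract}

\maketitle

\section{Introduction and statement of the results}

\subsection{Positive towers on closed manifolds}

Let $(M,g)$ be a smooth closed connected Riemannian manifold of dimension $n\ge3$ and of positive Yamabe type, and let $h\in C^\infty(M)$. We study, for small $\ve>0$, the positive solutions of
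\begin{equation}\label{eqY}
\triangle_gu+(c_nS_g+\ve h)u=u^{2^*-1}.
\end{equation}
Here $\triangle_g=-\mathrm{div}_g\nabla$, $S_g$ is the scalar curvature, $c_n=\frac{n-2}{4(n-1)}$ and $2^*=\frac{2n}{n-2}$. The standard bubble of scale $\mu$ and center $\xi$ is
$$\mathcal U_{\mu,\xi}=\mu^{\frac{n-2}2}\Big(\mu^2+\frac{d_g(\xi,\cdot)^2}{n(n-2)}\Big)^{-\frac{n-2}2}.$$
We call a family of solutions $(u_\ve)$ a \emph{tower of $k$ bubbles} if there are scales $\mu_\ell$ and centers $\xi_\ell$, $1\le\ell\le k$, with the following two properties as $\ve\to0$. First,
$$\mu_1\to0,\qquad \mu_\ell/\mu_{\ell-1}\to0,\qquad d_g(\xi_\ell,\xi_{\ell-1})=O(\mu_{\ell-1}).$$
Second, the quotient $u_\ve/\sum_\ell\mathcal U_{\mu_\ell,\xi_\ell}$ stays between two positive constants on $M$, and tends to $1$ uniformly on any ball about $\xi_1$ whose radius tends to $0$.

For the Yamabe equation, that is $\ve=0$, blow-up points are isolated and simple when $n\le24$ (Khuri, Marques and Schoen \cite{KMS}). For $\ve>0$, solutions with one bubble were built by Esposito, Pistoia and V\'etois \cite{EPV}. Towers have been obtained for $h\equiv1$ and $n\ge7$ in two situations.
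\begin{itemize}
\item Morabito, Pistoia and Vaira \cite{MPV} assume that $M$ is symmetric about a point $\xi_0$ with $\Weyl(\xi_0)\ne0$. They conjecture that the symmetry can be dropped if $\xi_0$ is a non-degenerate critical point of $|\Weyl|$.
\item Premoselli \cite{Pre} needs no symmetry, but assumes that $g$ is locally conformally flat and that its mass function has a non-degenerate critical point. He also treats functions $h$ adapted to a given critical point.
\end{itemize}
In both works $k$ is fixed before $\ve$ is taken small. We remove the geometric assumptions and reverse the order of the quantifiers.

\begin{theo}\label{main}
Let $(M,g)$ be a closed manifold of dimension $n\ge7$ and of positive Yamabe type, not conformally diffeomorphic to the round sphere, and let $h>0$. There is $\ve_0>0$ such that, for every $\ve\in(0,\ve_0)$ and every $k\ge1$, equation \eqref{eqY} has a positive solution $u_{\ve,k}$ with the following properties. For each $k$, the family $(u_{\ve,k})_\ve$ is a tower of $k$ bubbles. For each $\ve$, $\int_Mu_{\ve,k}^{2^*}\,dv_g\to\infty$ as $k\to\infty$.
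\end{theo}

If $n\le6$, or if $M$ is conformally the sphere, there are no towers with $k\ge2$; we recall the classical arguments in Proposition \ref{necessary}. Theorem \ref{main} therefore determines exactly which manifolds of positive Yamabe type carry towers.

The theorem also shows that the \emph{fixed} equation \eqref{eqY} has infinitely many positive solutions. So the energy bound in Druet's compactness theorem (\cite{Dru}, see also \cite{Heb}) is needed on each of these manifolds. On the round sphere, solutions of unbounded energy were found by Chen, Wei and Yan \cite{CWY} by means of symmetries. The existence of one positive solution for every coercive potential is the subject of a recent preprint of Chen and Ma \cite{CM}. We do not address multiplicity when $\ve$ is not small.

To say where the towers are located, let $m$ be the mass function, defined in \eqref{mass}, and set
$$(\cM,q)=\begin{cases}(m,\;n-2)&\text{if $g$ is locally conformally flat (l.c.f.),}\\ (|\Weyl|_g^2,\;4)&\text{otherwise,}\end{cases}\qquad \Gamma=\frac{|h|^q}{\cM^2}.$$
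We regard $\Gamma$ as a function on $\mathcal O=\{h>0,\ \cM>0\}$. A non-empty compact set $K\subset\mathcal O$ is called \emph{stable} if one of the following holds.
\begin{enumerate}
\item[(S1)] $K$ is an $n$-dimensional submanifold with smooth, possibly empty, boundary, and the outer normal derivative $\partial_\nu\Gamma$ is positive on all of $\partial K$ or negative on all of $\partial K$.
\item[(S2)] $K$ is a closed ball in a chart, $\nabla\Gamma\neq0$ on $\partial K$, and $\deg(\nabla\Gamma,K,0)\ne0$.
\end{enumerate}
In the next statement $W_{\mu,\xi}$ is the corrected bubble \eqref{defW}. It is comparable to $\mathcal U_{\mu,\xi}$, and $W_{\mu,\xi}/\mathcal U_{\mu,\xi}=1+O(\mu+d_g(\xi,\cdot))$. The constant $D_0$ is the integral of the $2^*$-th power of a Euclidean bubble.

\begin{theo}\label{precise}
Let $(M,g)$ be closed, of dimension $n\ge7$ and of positive Yamabe type, let $h\in C^\infty(M)$, and let $K$ be stable. There are $\ve_0,C,\sigma>0$ such that, for all $\ve\in(0,\ve_0)$ and all $k\ge1$, there are a positive solution $u_{\ve,k}$ of \eqref{eqY} and parameters $(\mu_\ell,\xi_\ell)_{1\le\ell\le k}$ with $\xi_1\in K$,
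\begin{equation}\label{rates}
\frac1C\le\frac{\mu_1^{q-2}}\ve\le C,\qquad \frac1C\le\frac1{\ve\mu_\ell^2}\Big(\frac{\mu_\ell}{\mu_{\ell-1}}\Big)^{\frac{n-2}2}\le C,\qquad d_g(\xi_\ell,\xi_{\ell-1})\le\mu_{\ell-1}
\end{equation}
for $2\le\ell\le k$, and
\begin{equation}\label{profile}
\Big|u_{\ve,k}-\sum_{\ell=1}^kW_{\mu_\ell,\xi_\ell}\Big|\le C\ve^\sigma\sum_{\ell=1}^k\mathcal U_{\mu_\ell,\xi_\ell},\qquad \Big|\int_M|u_{\ve,k}|^{2^*}dv_g-kD_0\Big|\le C\ve.
\end{equation}
Moreover $\nabla\Gamma(\xi_1)\to0$ as $\ve\to0$, uniformly in $k$.
\end{theo}

A small ball about a non-degenerate critical point $\xi_0$ of $\Gamma$ is stable, and then $\xi_1\to\xi_0$. For $h\equiv1$, Theorem \ref{precise} thus contains \cite[Theorem 1.1]{Pre} in the l.c.f.\ case, and proves the conjecture of \cite{MPV} in the other case.

Since nothing depends on $k$, we can let $k\to\infty$ with $\ve$ fixed.

\begin{theo}\label{infinite}
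In the setting of Theorem \ref{main} or \ref{precise}, and for every small $\ve>0$, there are a point $\xi_\infty\in M$ and a positive $u\in C^\infty(M\setminus\{\xi_\infty\})$ which solves \eqref{eqY} in the sense of distributions on $M$ and satisfies
$$0=\liminf_{x\to\xi_\infty}d_g(x,\xi_\infty)^{\frac{n-2}2}u(x)<\limsup_{x\to\xi_\infty}d_g(x,\xi_\infty)^{\frac{n-2}2}u(x)<\infty.$$
It satisfies \eqref{rates} and the first estimate in \eqref{profile} with $k=\infty$.
\end{theo}

For $\ve=0$, an isolated singularity is either removable or asymptotic to a Fowler solution, for flat metrics \cite{CGS} and for all metrics when $n\le29$ \cite{HJWXZ}. The singularity in Theorem \ref{infinite} is neither. Behavior of this kind was found by Chen and Lin \cite{CL} for the prescribed scalar curvature equation.

\subsection{Sign-changing towers for the Br\'ezis--Nirenberg problem}

Let $\Omega\subset\RR^n$ be a smooth bounded domain with Robin function $\xi\mapsto H(\xi,\xi)$, and consider
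\begin{equation}\label{BN}
\triangle u-\ve u=|u|^{2^*-2}u\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega.
\end{equation}
For $n\ge7$ this problem has infinitely many solutions \cite{DS}. Towers with alternating signs were built by Iacopetti and Vaira \cite{IV} in symmetric domains, and by Premoselli \cite{Pre}, for fixed $k$, at a non-degenerate critical point of the Robin function.

\begin{theo}\label{theoBN}
Let $\Omega\subset\RR^n$, $n\ge7$, be any smooth bounded domain. There are $\ve_0,C,\sigma>0$ such that, for all $\ve\in(0,\ve_0)$ and all $k\ge1$, problem \eqref{BN} has a solution with at least $k$ nodal domains which satisfies \eqref{rates} with $q=n-2$, and \eqref{profile} with $(-1)^{\ell-1}W_{\mu_\ell,\xi_\ell}$ in place of $W_{\mu_\ell,\xi_\ell}$.
\end{theo}

\subsection{Strategy of proof and outline}

We use a Lyapunov--Schmidt reduction with pointwise control of the remainder, as in \cite{Pre}. There the linear estimate is proved by an induction on the bubbles. We use instead a single weight whose logarithmic slope stays strictly below $\frac{n-2}2$ in absolute value. One blow-up argument then gives an estimate independent of $k$. Weights lying between indicial roots are familiar from gluing constructions such as \cite{MP,GJP}; the point here is that one of them is precise enough to detect the balancing conditions of every bubble.

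A second difficulty arises when $g$ is not l.c.f.\ and $n$ is large. The force that the second bubble exerts on the first can then exceed the force coming from the Weyl tensor. We translate the whole tower at once and use a Pohozaev identity, in which the internal forces cancel. Finally, Wa\.zewski's retraction argument replaces the non-degeneracy assumption.

Section \ref{notations} sets up the ansatz. Sections \ref{lin} and \ref{nonlin} perform the reduction. Section \ref{expansion} proves Theorems \ref{main} and \ref{precise}, Section \ref{limit} proves Theorem \ref{infinite}, and Section \ref{secBN} proves Theorem \ref{theoBN}. The estimates for one bubble are in the Appendix.

\section{Notations and approximate solutions}\label{notations}

Except in Proposition \ref{necessary}, we assume $n\ge7$. We put
$$a=\frac{n-2}2\ge\frac52,\qquad p=2^*-1=1+\frac2a,\qquad f(u)=|u|^{p-1}u,$$
$$L_\ve=\triangle_g+c_nS_g+\ve h,\qquad J(u)=\frac12\int_M uL_\ve u-\frac1{p+1}\int_M|u|^{p+1}.$$
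We treat \eqref{eqY} and \eqref{BN} together. For \eqref{eqY} we set $\kappa=1$. For \eqref{BN} we set $\kappa=-1$, $M=\overline\Omega$, $h\equiv-1$ and $\mathcal O=\Omega$, and $L_\ve$ carries Dirichlet conditions. This second setting counts as l.c.f., and all centers lie in a fixed compact subset of $\Omega$.

\emph{The symbols $\lesssim$, $\asymp$, $O(\cdot)$ and $o(\cdot)$, the last as $\ve\to0$, are always uniform in $k$, in the index of the bubble, and in the parameters.}

\subsection{The ansatz}

Let $U(y)=(1+\frac{|y|^2}{n(n-2)})^{-a}$, so that $\triangle U=U^p$ in $\RR^n$, and let $U_\mu=\mu^{-a}U(\cdot/\mu)$. Set
$$D_0=\int U^{p+1},\qquad D_1=\frac12\int U^2,\qquad D_2=\int U^p,\qquad\alpha_n=(n(n-2))^a.$$
Then $U\sim\alpha_n|y|^{2-n}$ at infinity, $D_2=(n-2)|\mathbb S^{n-1}|\alpha_n$, and
\begin{equation}\label{newton}
\alpha_n\int_{\RR^n}U^p(y)|y-z|^{2-n}dy=D_2U(z).
\end{equation}
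The solutions in $D^{1,2}(\RR^n)$ of $\triangle V=pU^{p-1}V$ are spanned by $V_0=-aU-y\cdot\nabla U$ and $V_j=-\partial U/\partial y_j$, $1\le j\le n$; see \cite{BE}.

We use the conformal normal coordinates of Lee and Parker \cite{LP}, depending smoothly on the base point as in \cite{EPV}. There is a smooth positive function $(\xi,x)\mapsto\Lambda_\xi(x)$ with $\Lambda_\xi(\xi)=1$ such that $g_\xi=\Lambda_\xi^{p-1}g$ satisfies, in its normal coordinates $y=y(\xi,x)$ at $\xi$,
\begin{equation}\label{cnc}
\det g_\xi=1+O(|y|^5),\qquad S_{g_\xi}=O(|y|^2),\qquad\sum_i\frac{\partial^2S_{g_\xi}}{\partial y_i^2}(0)=-\frac16|\Weyl(\xi)|_g^2.
\end{equation}
These coordinates are defined for $|y|<3r_0$, with $r_0>0$ fixed. Tangent spaces are identified with $\RR^n$ through smooth local orthonormal frames. In the l.c.f.\ case $g_\xi$ is flat for $|y|<3r_0$, and in $\Omega$ we take $\Lambda\equiv1$.

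Let $G_\ve$ be the Green function of $L_\ve$. In the l.c.f.\ case the mass is
\begin{equation}\label{mass}
m(\xi)=\lim_{x\to\xi}\Big(G_0(\xi,x)-\frac{\Lambda_\xi(x)|y|^{2-n}}{(n-2)|\mathbb S^{n-1}|}\Big).
\end{equation}
On a closed l.c.f.\ manifold which is not conformally the sphere, $m>0$ by Schoen and Yau \cite{SY}. In $\Omega$ we have $m(\xi)=-H(\xi,\xi)<0$. In both settings, $\kappa h>0$ and $\kappa\cM>0$ on $\mathcal O$.

For small $\ve$ we have $0<G_\ve\lesssim d_g^{2-n}$ and $|\nabla G_\ve|\lesssim d_g^{1-n}$, and $G_\ve\gtrsim d_g^{2-n}$ if $M$ is closed \cite{DHR,GW}. Let $\theta=\mu+d_g(\xi,\cdot)$ with $0<\mu\le1$. Giraud's lemma gives, for fixed $2<s<n$,
\begin{equation}\label{giraud}
|v|\le\theta^{-s}\quad\Longrightarrow\quad|L_\ve^{-1}v|+\theta|\nabla L_\ve^{-1}v|\lesssim\theta^{2-s}.
\end{equation}

Let $\chi$ be the $(n-2)$-th power of a smooth radial cutoff which equals $1$ for $|y|\le r_0$ and $0$ for $|y|\ge2r_0$. Thus $\chi^p$ is smooth. In the manner of Bahri and Brezis \cite{BB}, we define
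\begin{equation}\label{defW}
B=B_{\mu,\xi}=\Lambda_\xi\,\chi(y)U_\mu(y),\qquad W=W_{\mu,\xi}=L_\ve^{-1}(B^p),\qquad R=W-B.
\end{equation}
We write $\partial_0=\mu\,\partial/\partial\mu$, and $\partial_j$, $1\le j\le n$, for $\mu$ times the derivative in $\xi$ along the $j$-th vector of the frame. With $\iota_0=0$ and $\iota_j=1$ for $j\ge1$, we put
$$\bU=\mu^a\theta^{-2a}\asymp\mathcal U_{\mu,\xi},\qquad\rho=\ve\theta^2+\theta^q,\qquad\sigma_j=(\mu/\theta)^{\iota_j}.$$
The next two lemmas are variants of estimates in \cite{EPV}. They are proved in the Appendix.

\begin{lemma}\label{one}
For $0\le j\le n$ we have
\begin{align}
|R|+\theta|\nabla R|&\lesssim\rho\bU,&|\partial_jR|&\lesssim\sigma_j\rho\bU,\label{estR}\\
W+\theta|\nabla W|&\lesssim\bU,&|\partial_jW|&\lesssim\sigma_j\bU,\label{estW}\\
|L_\ve W-W^p|&\lesssim\rho\bU^p,&|(L_\ve-pW^{p-1})\partial_jW|&\lesssim\sigma_j\rho\bU^p,\label{eqW}
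\end{align}
and, for $|y|\le r_0$,
\begin{equation}\label{locW}
|W-U_\mu(y)|\lesssim\theta\bU,\qquad|\partial_jW-\mu^{-a}V_j(y/\mu)|\lesssim\theta\sigma_j\bU.
\end{equation}
If $M$ is closed, then $W\asymp\bU$.
\end{lemma}

\begin{lemma}\label{energy}
There is a positive constant multiple $b$ of $\cM$ such that
$$J(W_{\mu,\xi})=\frac{D_0}n+D_1h(\xi)\ve\mu^2-b(\xi)\mu^q+\mathcal E,$$
where $|\mathcal E|+|\mu\partial_\mu\mathcal E|+|\nabla_\xi\mathcal E|=o(\ve\mu^2+\mu^q)$ as $(\ve,\mu)\to0$, uniformly in $\xi$.
\end{lemma}

\subsection{The parameters}

Fix a stable set $K$ and an open set $K'$ with $K\subset K'\Subset\mathcal O$. Let $S_k$ be the set of all $(\xi_1,\tau_1,\dots,\tau_k,z_2,\dots,z_k)$ with
$$\xi_1\in K',\qquad|\tau_\ell|<\tfrac12,\qquad z_\ell\in T_{\xi_1}M,\quad|z_\ell|<\tfrac12.$$
Writing $\delta_\ell=\mu_\ell/\mu_{\ell-1}$, we define the scales and centers by
\begin{equation}\label{param}
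\begin{gathered}
\mu_1^{q-2}=(1+\tau_1)\frac{2D_1h(\xi_1)}{q\,b(\xi_1)}\,\ve,\qquad\delta_\ell^{a-2}=(1+\tau_\ell)\frac{2D_1|h(\xi_1)|}{aD_2}\,\ve\mu_{\ell-1}^2,\\
\xi_\ell=\exp^g_{\xi_1}\Big(\sum_{i=2}^\ell\mu_{i-1}z_i\Big)\qquad(2\le\ell\le k).
\end{gathered}
\end{equation}
This identifies $S_k$ with an open subset of $((0,\infty)\times M)^k$, and we use both systems of variables. Put $E_\ell=\ve\mu_\ell^2$ and $E_{k+1}=0$. By induction $\mu_\ell\le\mu_1$ for small $\ve$, and
\begin{equation}\label{scales}
E_1\asymp\mu_1^q,\qquad E_\ell\asymp\delta_\ell^a,\qquad E_{\ell-1}\asymp\delta_\ell^{a-2},\qquad\delta_{\ell+1}\le\delta_\ell\lesssim\ve^{\frac1{a-2}}\quad(\ell\ge2).
\end{equation}
Sums over the bubbles will therefore be dominated by their largest term. For example, $d_g(\xi_\ell,\xi_i)\le\mu_\ell$ for $i>\ell$.

An index $\ell$ on $W,R,\theta,\bU,\rho$ refers to $(\mu_\ell,\xi_\ell)$. The approximate solution is
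$$\cW=\sum_{\ell=1}^k\kappa^{\ell-1}W_\ell.$$
All bubbles can be described with one radial variable. Let
$$r=\mu_k+d_g(\xi_k,\cdot),\qquad\omega_\ell(r)=\min\Big(\frac r{\mu_\ell},\frac{\mu_\ell}r\Big),\qquad\omega=\max_\ell\omega_\ell.$$
Then
$$\theta_\ell\asymp\mu_\ell+r,\qquad\bU_\ell\asymp r^{-a}\omega_\ell^a,\qquad\sum_\ell\bU_\ell\asymp r^{-a}\omega^a.$$
Since $\omega_i\omega_\ell\le\omega_i(\mu_\ell)$, \eqref{scales} gives
\begin{equation}\label{others}
\sum_{i\ne\ell}\omega_i^a\lesssim E_\ell\,\omega_\ell^{-a},\qquad\sum_{i>\ell}\omega_i^a\lesssim E_{\ell+1}\,\omega_\ell^{-a}.
\end{equation}
We will use without comment that $\int_Mr^{-n}\phi(r)\,dv_g\lesssim\int\phi(r)\frac{dr}r$ for $\phi\ge0$. The last integral is taken over the range of $r$. Note that $n=2a+2$.

\subsection{Kernel elements}

Fix a smooth radial function $\zeta\ge0$, $\zeta\not\equiv0$, supported in $\{3\le|y|\le4\}$. By parity, $\int\zeta V_iV_j=0$ for $i\ne j$, and $\lambda_j:=\int\zeta V_j^2>0$. For $1\le\ell\le k$ and $0\le j\le n$ let
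$$Y_{\ell,j}(x)=\mu_\ell^{-a-2}(\zeta V_j)\big(y(\xi_\ell,x)/\mu_\ell\big).$$
We have $r\asymp\mu_\ell$ on the support of $Y_{\ell,j}$, so the supports for different $\ell$ are disjoint. The span of the $Y_{\ell,j}$ does not depend on the frames.

\section{Uniform pointwise estimates for the linear problem}\label{lin}

\subsection{The weight}

Let $\beta=\max(0,a-4)$ and $\gamma=\max(2,a-2)$. Note that $\beta\le a-\frac52$ and $\gamma\le a-\frac12$. Define
$$w(r)=\begin{cases}\ve r^2\omega(r)^{-\beta}&\text{if }r\le\mu_1,\\E_1(r/\mu_1)^{q-a-2}&\text{if }r\ge\mu_1.\end{cases}$$

\begin{lemma}\label{weight}
We have $w(\mu_\ell)=E_\ell$ and $|r\,(\log w)'|\le\gamma$. Moreover, for some $\sigma=\sigma(n)>0$,
\begin{equation}\label{small}
w\lesssim\ve^\sigma\omega^a,
\end{equation}
\begin{equation}\label{cross}
\int\Big(1+\frac r{\mu_1}\Big)\Big(w\,\omega^a+\sum_{i<\ell}\omega_i^a\omega_\ell^a\Big)\frac{dr}r\lesssim E_1.
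\end{equation}
\end{lemma}

\begin{proof}
The first two assertions follow from $\omega(\mu_\ell)=1$, $|r(\log\omega)'|\le1$ and $|q-a-2|=a-2$.

If $\mu_\ell\le r\le\mu_{\ell-1}$, then $\ve r^2=E_{\ell-1}\omega_{\ell-1}^2\lesssim\delta_\ell^{a-2}\omega^2$ and $\omega\ge\delta_\ell^{1/2}$. Hence $w\omega^{-a}\lesssim\delta_\ell^{(a-2-\beta)/2}\le\delta_\ell^{1/4}$. If $r\ge\mu_1$, then $w\omega^{-a}=E_1(r/\mu_1)^{q-2}\lesssim\mu_1^2$. This proves \eqref{small}.

We have $w\omega^a\le\ve r^2$ for $r\le\mu_1$. Since $q\le2a$, we have $w\omega^a\le E_1(\mu_1/r)^2$ for $r\ge\mu_1$. This bounds the first term in \eqref{cross}. A pair $i<\ell$ contributes at most $C(\mu_\ell/\mu_i)^a\log(\mu_i/\mu_\ell)$. The sum over all pairs is $\lesssim\sum_\ell\delta_\ell^{a-2}\lesssim E_1$.
\end{proof}

\subsection{The linear estimate}

For continuous functions $\vp,v$ and for $c=(c_{\ell,j})\in\RR^{k(n+1)}$, set
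$$\|\vp\|_*=\sup_M\frac{r^a|\vp|}{w(r)},\qquad\|v\|_{**}=\sup_M\frac{r^{a+2}|v|}{w(r)},\qquad|c|_*=\max_{\ell,j}\frac{|c_{\ell,j}|}{E_\ell}.$$

\begin{prop}\label{proplin}
There are $\ve_1,C_1>0$ with the following property. For all $\ve<\ve_1$, all $k\geq1$, all parameters in $S_k$ and all $v\in C^0(M)$, the problem
\begin{equation}\label{eqlin}
L_\ve\vp-f'(\cW)\vp=v+\sum_{\ell,j}c_{\ell,j}Y_{\ell,j},\qquad\int_M\vp Y_{\ell,j}=0\ \text{ for all }\ell,j
\end{equation}
has a unique solution $(\vp,c)$, and $\|\vp\|_*+|c|_*\le C_1\|v\|_{**}$.
\end{prop}

\begin{proof}
After applying $L_\ve^{-1}$, \eqref{eqlin} is a Fredholm problem of index zero on $C^0(M)\times\RR^{k(n+1)}$. So it suffices to prove the estimate. Suppose it fails. Then there is a sequence of solutions, with $\ve\to0$ and $k$ arbitrary, such that $\|\vp\|_*+|c|_*=1$ and $\|v\|_{**}\to0$.

\smallskip
\textbf{Step 1: the norm is carried by one bubble.} Let $\tilde w$ be $w$ or $w\omega^{1/4}$. Its logarithmic slope is at most $\gamma'=a-\frac14$ in absolute value, so
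$$\tilde w(r')\le\tilde w(r)\big((r'/r)^{\gamma'}+(r/r')^{\gamma'}\big).$$
Both numbers $a+2\pm\gamma'$ lie in $(2,n)$. Hence \eqref{giraud}, with $\theta=r$, gives
\begin{equation}\label{green}
|\tilde v|\le r^{-a-2}\tilde w\quad\Longrightarrow\quad|L_\ve^{-1}\tilde v|+r|\nabla L_\ve^{-1}\tilde v|\lesssim r^{-a}\tilde w.
\end{equation}
We have $f'(\cW)\lesssim r^{-2}\omega^2$, and $\omega\asymp1$ on the support of each $Y_{\ell,j}$. Thus \eqref{eqlin} and \eqref{green} yield
$$r^a|\vp|/w\lesssim\|v\|_{**}+\omega^{1/4}.$$
Consequently there is an index $\ell$, depending on the term of the sequence, such that either $\max_j|c_{\ell,j}|\ge E_\ell/2$, or $r^a|\vp|\ge w/2$ at a point where $r\asymp\mu_\ell$.

\smallskip
\textbf{Step 2: rescaling.} In the coordinates centered at $\xi_\ell$, let
$$\hat\vp(y)=E_\ell^{-1}\mu_\ell^a\vp(\mu_\ell y),\qquad\hat c_j=E_\ell^{-1}c_{\ell,j}.$$
Along a subsequence, $r/\mu_\ell$ converges to $\hat r=1+|y|$ if $\ell=k$, and to $\hat r=|y-z|$ with $|z|\le1$ if $\ell<k$. By \eqref{locW} and \eqref{others}, $\mu_\ell^2f'(\cW)\to pU^{p-1}$ locally uniformly on $\{\hat r>0\}$. By Lemma \ref{weight} and elliptic estimates, a subsequence of $(\hat\vp,\hat c)$ converges, locally in $C^1$ on that set. We keep the same notation for the limit. It is non-zero by Step 1, and
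$$\triangle\hat\vp-pU^{p-1}\hat\vp=\sum_j\hat c_j\zeta V_j,\qquad\int\hat\vp\,\zeta V_j=0,\qquad|\hat\vp|\le\hat r^{-a+\gamma}+\hat r^{-a-\gamma}.$$
Since $a+\gamma<n-2$, the possible singularity at $z$ is removable. Since $\gamma<a$, the function $\hat\vp$ decays at infinity and is the Newtonian potential of $\triangle\hat\vp$. Iterating this representation gives $|\hat\vp|+|y||\nabla\hat\vp|=O(|y|^{2-n})$ at infinity.

Testing the equation with $V_j$ now gives $\lambda_j\hat c_j=0$. So $\hat\vp$ is a combination of the $V_j$, and the orthogonality conditions force $\hat\vp=0$. This is a contradiction.
\end{proof}

\section{The nonlinear problem}\label{nonlin}

\begin{lemma}\label{error}
We have $\|f(\cW)-L_\ve\cW\|_{**}\lesssim1$.
\end{lemma}

\begin{proof}
At a given point, choose $\ell$ with $\omega_\ell=\omega$. By \eqref{estW} and \eqref{eqW},
$$r^{a+2}|f(\cW)-L_\ve\cW|\lesssim\rho_\ell\,\omega^{a+2}+\omega^2\sum_{i\ne\ell}\omega_i^a.$$
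If $r\ge\mu_1$, then $\ell=1$, $\rho_1\lesssim E_1(r/\mu_1)^q$ and $\sum_{i>1}\omega_i^a\lesssim E_2\omega^a$. The right-hand side is then $O(w)$.

Let $r\le\mu_1$. Then $\theta_\ell^{q-2}\lesssim\ve$ and $\theta_\ell\omega_\ell\lesssim r$, so $\rho_\ell\omega^2\lesssim\ve r^2\le w$. Since $\ve r^2\omega^{4-a}\le w$, it remains to show that
$$\sum_{i\ne\ell}\omega_i^a\lesssim\ve r^2\omega^{2-a}.$$
If $r\ge\mu_\ell$, this is \eqref{others}, because $E_\ell=\ve r^2\omega^2$. If $r\le\mu_\ell$, the terms $i<\ell$ add up to $O(E_\ell\omega^a)=O(\ve r^2\omega^{a-2})$. For the terms $i>\ell$ we use \eqref{others} and $E_{\ell+1}=\ve r^2\omega_{\ell+1}^2\le\ve r^2\omega^2$.
\end{proof}

\begin{prop}\label{propnonlin}
For $\ve$ small, independently of $k$, there is a $C^1$ map $(\vp,c)$ on $S_k$ such that $u=\cW+\vp$ satisfies
\begin{equation}\label{eqnonlin}
L_\ve u-f(u)=\sum_{\ell,j}c_{\ell,j}Y_{\ell,j},\qquad\int_M\vp Y_{\ell,j}=0,
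\end{equation}
\begin{equation}\label{estphi}
|\vp|+r|\nabla\vp|\lesssim r^{-a}w,\qquad|c_{\ell,j}|\lesssim E_\ell.
\end{equation}
The function $F=J(u)$ is $C^1$ on $S_k$, and $c=0$ at each of its critical points.
\end{prop}

\begin{proof}
Problem \eqref{eqnonlin} is \eqref{eqlin} with $v=f(\cW)-L_\ve\cW+N(\vp)$, where $N(\vp)=f(\cW+\vp)-f(\cW)-f'(\cW)\vp$. Since $1<p<2$,
\begin{equation}\label{holder}
|f'(s+t)-f'(s)|\le p|t|^{p-1}.
\end{equation}
Also $(r^{-a}w)^{p-1}=o(r^{-2})$ by \eqref{small}. So on any fixed ball for $\|\cdot\|_*$, the map $N$ has Lipschitz constant $o(1)$ from $\|\cdot\|_*$ to $\|\cdot\|_{**}$. By Proposition \ref{proplin}, Lemma \ref{error} and the contraction principle, there is a solution with $\|\vp\|_*+|c|_*\le C_2$, and it is unique among those with $\|\vp\|_*\le2C_2$. The gradient bound follows from \eqref{green}.

By \eqref{holder}, the linearization of \eqref{eqnonlin} at this solution is a small perturbation of \eqref{eqlin}, so it is invertible. The implicit function theorem and uniqueness show that $(\vp,c)$ is $C^1$ with values in $C^0(M)\times\RR^{k(n+1)}$. By the equation, $u$ is also $C^1$ with values in $H^1$.

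Let $\partial_{\ell,j}$ be the derivative $\partial_j$ acting on $(\mu_\ell,\xi_\ell)$, the other scales and centers being fixed. Put $Z_{\ell,j}=\kappa^{\ell-1}\partial_{\ell,j}W_\ell$. Differentiating the orthogonality conditions, we get
\begin{equation}\label{dF}
\partial_{\ell,j}F=\sum_{i,j'}c_{i,j'}\int_MY_{i,j'}Z_{\ell,j}-\sum_{j'}c_{\ell,j'}\int_M\vp\,\partial_{\ell,j}Y_{\ell,j'}.
\end{equation}
The last integrals are $O(E_\ell)$ by \eqref{estphi}. By \eqref{locW}, $\int Y_{\ell,j'}Z_{\ell,j}$ is $\pm\lambda_j+o(1)$ if $j'=j$, and $o(1)$ otherwise. For $i\ne\ell$ the integrals $\int Y_{i,j'}Z_{\ell,j}$ are $O(\omega_\ell(\mu_i)^a)$, and these bounds add up to $O(E_\ell)$. The linear system \eqref{dF} in the unknown $c$ is thus strictly diagonally dominant. Hence $dF=0$ implies $c=0$.
\end{proof}

\section{Expansion of the reduced gradient and proof of Theorems \ref{main} and \ref{precise}}\label{expansion}

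\subsection{Moving one bubble}

\begin{prop}\label{grad}
In the variables $(\mu_\ell,\xi_\ell)_{1\le\ell\le k}$ we have
$$\mu_1\partial_{\mu_1}F=2D_1h(\xi_1)E_1-q\,b(\xi_1)\mu_1^q+o(E_1)$$
and, for $2\le\ell\le k$,
\begin{align*}
\mu_\ell\partial_{\mu_\ell}F&=2D_1h(\xi_1)E_\ell-\kappa aD_2\delta_\ell^aU(z_\ell)+o(E_\ell),\\
\mu_{\ell-1}\nabla_{\xi_\ell}F&=-\kappa D_2\delta_\ell^a\nabla U(z_\ell)+o(E_\ell).
\end{align*}
\end{prop}

\begin{proof}
Fix $(\ell,j)$, with $j=0$ if $\ell=1$. Write $\iota=\iota_j$, $Z=Z_{\ell,j}$, and
$$\psi=u-\kappa^{\ell-1}W_\ell,\qquad\mathcal N=f(u)-f(\kappa^{\ell-1}W_\ell)-pW_\ell^{p-1}\psi.$$
By \eqref{dF}, $\partial_{\ell,j}F=dJ(u)[Z]+O(E_\ell^2)$. Integrating by parts,
\begin{equation}\label{split}
\partial_{\ell,j}F=\partial_{\ell,j}J(W_\ell)+\int_M\psi\,(L_\ve-pW_\ell^{p-1})Z-\int_M\mathcal NZ+O(E_\ell^2).
\end{equation}
From \eqref{holder}, \eqref{estW}, \eqref{others}, \eqref{estphi} and Lemma \ref{weight} we have, on all of $M$,
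\begin{equation}\label{basic}
|\mathcal N|\lesssim|\psi|^p,\qquad r^a|Z|\lesssim\omega_\ell^a\min(1,\mu_\ell/r)^\iota,\qquad r^a|\psi|\lesssim\min(1,E_\ell\omega_\ell^{-a}).
\end{equation}

\textbf{Step 1: the linear term.} Since $\rho_\ell\lesssim\theta_\ell^{3/2}$, \eqref{eqW} and \eqref{basic} bound the first integral in \eqref{split} by
$$CE_\ell\int(\mu_\ell+r)^{3/2}\omega_\ell^2\frac{dr}r\lesssim E_\ell\mu_\ell^{3/2}.$$

\textbf{Step 2: the inner region.} Let $A=\{r\le\mu_\ell\}$ if $\ell\ge2$, and $A=M$ if $\ell=1$. On $A$ we have $w\le E_\ell\omega_\ell^{2-a}$ and $\sum_{i<\ell}\omega_i^a\lesssim E_\ell$. Therefore
$$r^a|\psi|\lesssim E_\ell\omega_\ell^{2-a}+\sum_{i>\ell}\omega_i^a\quad\text{on }A.$$
Since $(a-2)p<a$, and $\omega_i\omega_\ell\le\mu_i/\mu_\ell$ for $i>\ell$, it follows that
$$\int_A|\mathcal NZ|\lesssim E_\ell^p\int\omega_\ell^{a-(a-2)p}\frac{dr}r+\sum_{i>\ell}\int\omega_i^{a+2}\omega_\ell^a\frac{dr}r\lesssim E_\ell^p+E_{\ell+1}.$$
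With Lemma \ref{energy}, this proves the case $\ell=1$.

Let now $\ell\ge2$. We have $\mu_\ell\le\delta_\ell$, $E_\ell^p\asymp E_\ell\delta_\ell^2$ and $E_{\ell+1}\le E_\ell\delta_\ell^2$. So all the errors met so far are $o(E_\ell\delta_\ell)$.

\smallskip
\textbf{Step 3: the outer region.} Fix $T>1$. By \eqref{basic}, the region $\mu_\ell\le r\le\mu_{\ell-1}/T$ contributes to $\int|\mathcal NZ|$ at most
$$CE_\ell^p\int_{\mu_\ell}^{\mu_{\ell-1}/T}\Big(\frac r{\mu_\ell}\Big)^{2-\iota}\frac{dr}r\lesssim T^{-1}\delta_\ell^{a+\iota}.$$
The region $r\ge T\mu_{\ell-1}$ contributes at most
$$C\int_{T\mu_{\ell-1}}^\infty\Big(\frac{\mu_\ell}r\Big)^{a+\iota}\frac{dr}r\lesssim T^{-1}\delta_\ell^{a+\iota}.$$
In the remaining region, take the coordinates centered at $\xi_{\ell-1}$ and rescale them by $\mu_{\ell-1}$. Then $r/\mu_{\ell-1}=|y-z_\ell|+o(1)$. By \eqref{locW}, \eqref{others} and \eqref{estphi}, we have there, uniformly,
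$$\mu_{\ell-1}^{a+2}\mathcal N=\kappa^{\ell-2}U^p(y)+o(1),\qquad\mu_{\ell-1}^aZ=\kappa^{\ell-1}\delta_\ell^{a+\iota}\big(\Pi_j(y-z_\ell)+o(1)\big).$$
Here $\Pi_0=a\alpha_n|y|^{2-n}$ and $\Pi_j=-\alpha_n\frac{\partial}{\partial y_j}|y|^{2-n}$ are the leading terms of $V_0$ and $V_j$ at infinity. We let $\ve\to0$, then $T\to\infty$, and use \eqref{newton} and its derivative. This gives
$$\int_M\mathcal NZ=\begin{cases}\kappa aD_2\delta_\ell^aU(z_\ell)+o(E_\ell)&\text{if }j=0,\\ \kappa D_2\delta_\ell^{a+1}\frac{\partial U}{\partial y_j}(z_\ell)+o(E_\ell\delta_\ell)&\text{if }j\ge1.\end{cases}$$

Finally, $\mu_\ell^q\asymp(\mu_\ell/\mu_1)^{q-2}E_\ell=o(E_\ell)$. So Lemma \ref{energy} gives $\partial_{\ell,0}J(W_\ell)=2D_1h(\xi_1)E_\ell+o(E_\ell)$, and $\partial_{\ell,j}J(W_\ell)=O(\mu_\ell E_\ell)=o(\delta_\ell E_\ell)$ for $j\ge1$. We conclude by \eqref{split}.
\end{proof}

\subsection{Moving the whole tower}

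Let $e\in T_{\xi_1}M$ be a unit vector. Let $\cD$ be the derivative on $S_k$ obtained by moving $\xi_1$ with velocity $e$, transporting the $z_\ell$ in parallel, and keeping all the $\mu_\ell$ fixed. Adding up the formulas of Proposition \ref{grad} would leave an error $o(E_2/\mu_1)$ in $\cD F$, which can exceed $E_1$. We argue differently.

\begin{prop}\label{transl}
Let $\Phi=D_1h(\xi_1)\ve\mu_1^2-b(\xi_1)\mu_1^q$. Then $\cD F=\cD\Phi+o(E_1)$.
\end{prop}

\begin{proof}
Let $P_s$ be the parallel transport along $\xi(s)=\exp^g_{\xi_1}(se)$. Define a vector field near $\xi_1$ by
$$X(\exp^g_{\xi_1}v)=\frac d{ds}\Big|_{s=0}\exp^g_{\xi(s)}(P_sv),$$
and cut it off outside a fixed small ball. Along each geodesic issuing from $\xi_1$, it is a Jacobi field with zero initial derivative. So $\nabla X(\xi_1)=0$ and $|\nabla X|\lesssim\theta_1$. By \eqref{param}, $\cD\xi_\ell=X(\xi_\ell)$ for all $\ell$.

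Let $\cT=\cD+X$, where $X$ differentiates in $x$, and let $\mathcal P(v)=dJ(v)[Xv]$. Then
\begin{equation}\label{comoving}
\cD F-\sum_\ell\cD J(W_\ell)=dJ(u)[\cT u]-\sum_\ell dJ(W_\ell)[\cT W_\ell]-\Big(\mathcal P(u)-\sum_\ell\mathcal P(W_\ell)\Big).
\end{equation}
By Lemma \ref{energy}, $\sum_\ell\cD J(W_\ell)=\cD\Phi+o(E_1)+O(E_2)$, and $E_2=o(E_1)$. It remains to show that the right-hand side of \eqref{comoving} is $o(E_1)$.

\smallskip
\textbf{Step 1: the terms with $\cT$.} On functions of $(\xi_\ell,x)$, the operator $\cT$ acts as the vector field $(X,X)$ on $M\times M$. This field is tangent to the diagonal, so it preserves the order of vanishing there. With $y=y(\xi_\ell,x)$ we obtain
$$\cT y=O(|y|),\qquad\cT\Lambda_{\xi_\ell}=O(|y|),\qquad\cT|y|^2=(\mathcal L_Xg)_{\xi_\ell}(y,y)+O(|y|^3)=O(\theta_1|y|^2).$$
Hence $|\cT Y_{\ell,j}|\lesssim\mu_\ell^{-a-2}$ and $|\cT B_{\mu_\ell,\xi_\ell}|\lesssim\theta_1\bU_\ell$. By \eqref{estR}, $|\cT R_\ell|\lesssim\theta_\ell^{-1}\rho_\ell\bU_\ell\lesssim\theta_1\bU_\ell$. Thus $|\cT W_\ell|\lesssim\theta_1\bU_\ell$.

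We have $\theta_1\lesssim\mu_1\theta_\ell/\mu_\ell$, $\rho_\ell\lesssim E_\ell(\theta_\ell/\mu_\ell)^q$ and $q+1<n$. So \eqref{eqW} gives
$$|dJ(W_\ell)[\cT W_\ell]|\lesssim\int_M\theta_1\rho_\ell\bU_\ell^{p+1}\lesssim\mu_1E_\ell.$$
Next, $\int Y_{\ell,j}\cT\cW=O(\mu_1)$. The orthogonality conditions and an integration by parts give
$$\int_MY_{\ell,j}\cT\vp=-\int_M\vp\,(\cT Y_{\ell,j}+Y_{\ell,j}\,\mathrm{div}X)=O(E_\ell).$$
By \eqref{eqnonlin} and \eqref{estphi}, $|dJ(u)[\cT u]|\lesssim\sum_\ell E_\ell(\mu_1+E_\ell)=o(E_1)$.

\smallskip
\textbf{Step 2: the Pohozaev terms.} Let $h_\ve=c_nS_g+\ve h$. Integration by parts gives
$$\mathcal P(v)=\int_M\Big[\langle\nabla_{\nabla v}X,\nabla v\rangle-\Big(\frac{|\nabla v|^2+h_\ve v^2}2-\frac{|v|^{p+1}}{p+1}\Big)\mathrm{div}X-\frac12(Xh_\ve)v^2\Big].$$
In the quadratic part of $\mathcal P(u)-\sum_\ell\mathcal P(W_\ell)$, every remaining product involves $\vp$ or two different bubbles. For the last power, we compare $u$ with the largest bubble at each point and get
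\begin{equation}\label{power}
\Big||u|^{p+1}-\sum_\ell W_\ell^{p+1}\Big|\lesssim r^{-n}\Big(w\,\omega^a+\sum_{i<\ell}\omega_i^a\omega_\ell^a\Big).
\end{equation}
Now $|\nabla X|+r^2\lesssim\mu_1+r$. By \eqref{estW}, \eqref{estphi}, \eqref{small} and \eqref{cross},
$$\Big|\mathcal P(u)-\sum_\ell\mathcal P(W_\ell)\Big|\lesssim\int(\mu_1+r)\Big(w\,\omega^a+\sum_{i<\ell}\omega_i^a\omega_\ell^a\Big)\frac{dr}r\lesssim\mu_1E_1.$$
This completes the proof.
\end{proof}

\subsection{The reduced problem}

We now pass to the variables $(\xi_1,\tau,z)$. Let $\widetilde\nabla F\in T_{\xi_1}M$ be the gradient in $\xi_1$ when $\tau$ is fixed and the $z_\ell$ are transported in parallel. Put $z_1=0$.

\begin{lemma}\label{reduced}
There are positive functions $A_0,A_\ell,A_\ell'$ on $S_k$ such that
\begin{align*}
\kappa\,\partial_{\tau_\ell}F&=A_\ell\big(1-(1+\tau_\ell)U(z_\ell)+o(1)\big)&&(1\le\ell\le k),\\
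\kappa\,\nabla_{z_\ell}F&=A_\ell'\big(-\nabla U(z_\ell)+o(1)\big)&&(2\le\ell\le k),\\
\kappa\,\widetilde\nabla F&=A_0\big(\nabla\Gamma(\xi_1)+o(1)\big).
\end{align*}
\end{lemma}

\begin{proof}
Changing $\tau_\ell$ leaves $\mu_1,\dots,\mu_{\ell-1}$ and $\xi_1,\dots,\xi_\ell$ fixed, and $\partial_{\tau_\ell}\log\mu_\ell\asymp1$ is positive. Since $\frac a{a-2}\le5$, \eqref{param} gives $|\partial_{\tau_\ell}\log\mu_i|\lesssim5^{i-\ell}$ and $|\partial_{\tau_\ell}\xi_i|\lesssim\mu_\ell$ for $i>\ell$. By Proposition \ref{grad}, the bubbles $i>\ell$ contribute to $\partial_{\tau_\ell}F$ at most
$$C\sum_{i>\ell}\Big(5^{i-\ell}E_i+\frac{\mu_\ell}{\mu_{i-1}}E_i\Big)\lesssim E_{\ell+1}=o(E_\ell).$$
By Proposition \ref{grad} and \eqref{param},
$$\kappa\mu_\ell\partial_{\mu_\ell}F=2D_1|h(\xi_1)|E_\ell\big(1-(1+\tau_\ell)U(z_\ell)+o(1)\big).$$
This proves the first formula, with $A_\ell\asymp E_\ell$.

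Changing $z_\ell$ moves only the $\xi_i$ with $i\ge\ell$, and $\partial\xi_i/\partial z_\ell=\mu_{\ell-1}(\mathrm{Id}+o(1))$. The bubbles $i>\ell$ contribute $O(E_{\ell+1}/\delta_\ell)=O(E_\ell\delta_\ell)$. This proves the second formula, with $A_\ell'=D_2\delta_\ell^a$.

For the third, we have
$$\langle\widetilde\nabla F,e\rangle=\cD F-\sum_\ell(\cD\tau_\ell)\,\partial_{\tau_\ell}F,$$
and $\cD\tau_\ell=O(1)$ by \eqref{param}. The same identity holds for $\Phi$. We have just seen that $\partial_{\tau_1}(F-\Phi)=o(E_1)$ and $\sum_{\ell\ge2}|\partial_{\tau_\ell}F|\lesssim E_2$. So Proposition \ref{transl} gives $\widetilde\nabla F=\widetilde\nabla\Phi+o(E_1)$. By \eqref{param},
$$\kappa\Phi=D_1|h(\xi_1)|E_1\Big(1-\frac{2(1+\tau_1)}q\Big)=\ve^{\frac q{q-2}}\,\Psi(\tau_1)\,\Gamma(\xi_1)^{\frac1{q-2}},$$
where $\Psi$ is continuous and positive on $[-\frac12,\frac12]$. Since $E_1\asymp\ve^{q/(q-2)}$, the third formula follows.
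\end{proof}

\begin{prop}\label{critical}
For $\ve$ small, independently of $k$, the function $F$ has a critical point in
$$\Sigma=\{\xi_1\in K,\ |\tau_\ell|\le\tfrac14,\ |z_\ell|\le\tfrac14\text{ for all }\ell\}.$$
\end{prop}

\begin{proof}
We have $1-\frac{|z|^2}{2n}\le U(z)\le1$, and $z\cdot\nabla U(z)<0$ for $z\ne0$. By Lemma \ref{reduced}, for small $\ve$ the following inequalities hold on the faces of $\Sigma$:
\begin{equation}\label{faces}
\begin{aligned}
\kappa\,\tau_\ell\,\partial_{\tau_\ell}F&<0&&\text{where }|\tau_\ell|=\tfrac14,\\
\kappa\,z_\ell\cdot\nabla_{z_\ell}F&>0&&\text{where }|z_\ell|=\tfrac14,\\
\kappa\,\langle\nabla\Gamma,\widetilde\nabla F\rangle&>0&&\text{where }\xi_1\in\partial K.
\end{aligned}
\end{equation}

Assume (S2). Then $\Sigma$ is a product of balls. By \eqref{faces}, the linear homotopy from $\kappa(\widetilde\nabla F,\partial_\tau F,\nabla_zF)$ to $(\nabla\Gamma,-\tau,z)$ has no zero on $\partial\Sigma$. The second map has non-zero degree, so $dF$ vanishes in $\Sigma$.

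Assume (S1), and suppose that $F$ has no critical point in $\Sigma$. To the three types of faces we attach the vector fields $\tau_\ell\partial_{\tau_\ell}$, $-z_\ell\cdot\nabla_{z_\ell}$ and $-\langle\nabla\Gamma,\widetilde\nabla\rangle$. On its own face, each field decreases $\kappa F$ and is transverse. It is tangent to all the other faces. Near a boundary point of $\Sigma$, take the sum of the fields attached to the faces through that point. Near an interior point, take any smooth field that decreases $\kappa F$. A partition of unity gives a smooth field $\mathcal X$ near $\Sigma$ such that $\kappa\,dF(\mathcal X)<0$ on $\Sigma$ and $\mathcal X$ crosses each face in the same direction as the field attached to it.

Let $Q=[-\frac14,\frac14]^k$ if $\partial K=\emptyset$ or $\partial_\nu\Gamma>0$, and $Q=K\times[-\frac14,\frac14]^k$ otherwise. The natural projection $\pi:\Sigma\to Q$ has a continuous section $s$, obtained by setting $z=0$ and, in the first case, fixing $\xi_1$. The faces on which $\mathcal X$ points outwards form the closed set $\Sigma^-=\pi^{-1}(\partial Q)$.

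By compactness, $\kappa F$ decreases at a definite rate along the orbits in $\Sigma$. So each orbit reaches $\Sigma^-$ in finite time. It then leaves $\Sigma$ immediately, by transversality. The first hitting point therefore defines a continuous retraction $\mathcal R:\Sigma\to\Sigma^-$, and $\pi\circ\mathcal R\circ s$ retracts $Q$ onto $\partial Q$. But $Q$ is a compact topological manifold with non-empty boundary. The mod $2$ fundamental class of $\partial Q$ is non-zero in $\partial Q$ and zero in $Q$, so no such retraction exists.
\end{proof}

\begin{proof}[Proof of Theorem \ref{precise}]
At the critical point given by Proposition \ref{critical}, the function $u=\cW+\vp$ solves $L_\ve u=f(u)$, by Proposition \ref{propnonlin}. The estimates \eqref{rates} follow from \eqref{param}. By \eqref{estphi} and \eqref{small}, $|\vp|\lesssim\ve^\sigma\sum_\ell\bU_\ell$, which is the first estimate in \eqref{profile}. Since $W_\ell\asymp\bU_\ell$, the solution $u$ is positive, and hence smooth.

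By \eqref{cnc} and \eqref{estR}, $\int W_\ell^{p+1}=D_0+O(E_\ell)$. With \eqref{power} and \eqref{cross}, this gives $\int|u|^{p+1}=kD_0+O(E_1)$. Finally, Lemma \ref{reduced} shows that $\nabla\Gamma(\xi_1)=o(1)$ at a critical point.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If $g$ is l.c.f., then $\mathcal O=M$ by the positive mass theorem. Otherwise $\mathcal O=\{\Weyl\ne0\}$ is non-empty, and $\Gamma\to+\infty$ at $\partial\mathcal O$. In both cases the sublevel sets of $\Gamma$ are compact. By Sard's theorem we may choose $t>\min\Gamma$ which is not a critical value. Then $K=\{\Gamma\le t\}$ satisfies (S1). Theorem \ref{precise} applies, and \eqref{rates}, \eqref{profile} and \eqref{locW} give both assertions.
\end{proof}

\section{Infinite towers and necessity of the assumptions}\label{limit}

\begin{proof}[Proof of Theorem \ref{infinite}]
Fix $\ve$, and denote the parameters of $u_{\ve,k}$ by $(\mu_\ell^k,\xi_\ell^k)$. By \eqref{param}, for each $\ell$ the scale $\mu_\ell^k$ is bounded away from $0$ independently of $k$. Along a diagonal subsequence, $(\mu_\ell^k,\xi_\ell^k)\to(\mu_\ell,\xi_\ell)$ for every $\ell$, and the limits satisfy \eqref{rates}. Since $d_g(\xi_\ell^k,\xi_i^k)\le\mu_\ell^k$ for $i>\ell$, the sequences $(\xi_\ell)$ and $(\xi_k^k)$ have a common limit $\xi_\infty$.

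We have $u_{\ve,k}\lesssim d_g(\cdot,\xi_k^k)^{-a}$. By elliptic estimates, a further subsequence converges in $C^2_{loc}(M\setminus\{\xi_\infty\})$ to a function $u$. Since $ap<n$, the functions $u_{\ve,k}^p$ are uniformly integrable, so $u$ solves \eqref{eqY} on $M$ in the sense of distributions. The sums in \eqref{profile} have uniformly small tails on compact subsets of $M\setminus\{\xi_\infty\}$, so the pointwise estimate passes to the limit. With $d=d_g(\cdot,\xi_\infty)$, it gives
$$d^au\asymp\sup_{\ell\ge1}\min(d/\mu_\ell,\mu_\ell/d)^a.$$
The right-hand side is positive and at most $1$. It equals $1$ where $d=\mu_\ell$. It equals $\delta_\ell^{a/2}$ where $d=\sqrt{\mu_\ell\mu_{\ell-1}}$, and $\delta_\ell\to0$ as $\ell\to\infty$.
\end{proof}

The next proposition is included for completeness. The restriction on the dimension is pointed out in \cite{Pre} as a consequence of the arguments of \cite{Dru}. The restriction on the conformal class is an obstruction of Kazdan--Warner type.

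\begin{prop}\label{necessary}
Let $n\ge3$ and $h>0$. If \eqref{eqY} has a tower of $k\ge2$ bubbles, then $n\ge7$ and $(M,g)$ is not conformally diffeomorphic to the round sphere.
\end{prop}

\begin{proof}
Let $t=\sqrt{\mu_k\mu_{k-1}}$, and use $g$-normal coordinates at $\xi_k$. On $B(0,2t)$ we have $u_\ve\lesssim\bU_k$. Elliptic estimates give $\theta_k^i|\nabla^iu_\ve|\lesssim\bU_k$ on $B(0,t)$ for $i\le2$. So the Euclidean Laplacian satisfies $|\triangle u_\ve-u_\ve^p|\lesssim\bU_k$ there. Along a subsequence, $\mu_{k-1}^au_\ve(ty)\to\alpha_n|y|^{2-n}+\lambda$ in $C^1_{loc}(\RR^n\setminus\{0\})$, with $\lambda>0$.

Multiply $\triangle u_\ve-u_\ve^p$ by $y\cdot\nabla u_\ve+au_\ve$ and integrate over $B(0,t)$. The result is the Pohozaev boundary term, which equals $(aD_2\lambda+o(1))\delta_k^a$. If $n\le6$, that is $a\le2$, we get
$$\delta_k^a\lesssim\int_{B(0,t)}\bU_k^2\lesssim\mu_k^2\int_1^{2\delta_k^{-1/2}}s^{4-2a}\,s^{-3}\,ds\lesssim\mu_{k-1}^2\delta_k^a,$$
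which is impossible. So $n\ge7$.

Suppose now that $M$ is conformally the sphere. A conformal change, which multiplies $u_\ve$ and $h$ by fixed positive functions, makes $g$ round. Testing \eqref{eqY} with $Xu_\ve+\frac an(\mathrm{div}X)u_\ve$, where $X$ is a conformal vector field, gives
$$\int_M\Big(Xh+\frac2nh\,\mathrm{div}X\Big)u_\ve^2=0.$$
Along a subsequence, $\xi_1\to\xi_0$. We have $\int u_\ve^2\gtrsim\mu_1^2$, and $u_\ve^2\lesssim\mu_1^{n-2}$ away from $\xi_0$. So $u_\ve^2/\int u_\ve^2$ converges to the Dirac mass at $\xi_0$. The choice $X=\nabla\cos d_g(\xi_0,\cdot)$ gives $h(\xi_0)=0$, a contradiction.
\end{proof}

\section{Sign-changing towers for the Br\'ezis--Nirenberg problem}\label{secBN}

\begin{proof}[Proof of Theorem \ref{theoBN}]
Sections \ref{notations} to \ref{expansion} cover the case $\kappa=-1$, in which $\Gamma(\xi)=H(\xi,\xi)^{-2}$. The Robin function is positive and tends to $+\infty$ at $\partial\Omega$. So for any regular value $t$ above its minimum, the set $K=\{\xi:H(\xi,\xi)\le t\}$ satisfies (S1).

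Propositions \ref{propnonlin} and \ref{critical} give a solution $u=\sum_\ell(-1)^{\ell-1}W_\ell+\vp$ of \eqref{BN}. The estimates \eqref{rates} and \eqref{profile} follow as in the proof of Theorem \ref{precise}. By \eqref{locW}, \eqref{others} and \eqref{estphi}, $u$ has the sign $(-1)^{\ell-1}$ on the sphere $\{|x-\xi_k|=3\mu_\ell\}$. These $k$ spheres are nested, so they lie in $k$ different nodal domains.
\end{proof}

\appendix

\section{Technical results}

Let $e_0=L_0B-B^p$, so that $R=-L_\ve^{-1}(\ve hB+e_0)$. Conformal covariance and the formula for the Laplacian of a radial function give
\begin{equation}\label{e0}
\Lambda_\xi^{-p}e_0=\chi\Big(c_nS_{g_\xi}+\frac{y\cdot\nabla\log\sqrt{\det g_\xi}}{n\mu^2+|y|^2/(n-2)}\Big)U_\mu+\mu^a\varpi(\mu^2,\xi,y).
\end{equation}
Here $\varpi$ is smooth up to $\mu=0$ and supported in $\{r_0\le|y|\le2r_0\}$. In the l.c.f.\ case only the last term is present.

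\subsection{Proof of Lemma \ref{one}}

The derivative of $y(\xi,x)$ in $\xi$ is $-\mathrm{Id}+O(|y|)$. Hence \eqref{estW} and \eqref{locW} hold with $B$ in place of $W$.

If $g$ is not l.c.f., then \eqref{cnc} and \eqref{e0} give $|e_0|\lesssim\theta^2\bU$ and $|\partial_je_0|\lesssim\sigma_j\theta^2\bU$. Then \eqref{estR} follows from \eqref{giraud} with $s\in\{n-4,\dots,n-1\}$. If $g$ is l.c.f., then $|e_0|\lesssim\mu^a$ and $|\partial_je_0|\lesssim\mu^{a+\iota_j}$. The same bounds hold in $C^1(M)$ after applying $L_\ve^{-1}$, and $\mu^a=\theta^q\bU$. The term $\ve hB$ is treated by \eqref{giraud} as before. This proves \eqref{estR}. Since $\rho\lesssim\theta^2$, we also get \eqref{estW} and \eqref{locW}.

We have $L_\ve W=B^p$ and $L_\ve\partial_jW=pB^{p-1}\partial_jB$. Where $\chi=1$ we have $B\asymp\bU$ and $|W^{p-1}-B^{p-1}|\le B^{p-2}|R|$. Elsewhere $\rho\asymp1$. This gives \eqref{eqW}.

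If $M$ is closed, restrict the integral $W=\int G_\ve B^p$ to the ball of radius $\mu$ about $\xi$ and use $G_\ve\gtrsim d_g^{2-n}$. This gives $W\gtrsim\bU$. \qed

\subsection{Proof of Lemma \ref{energy}}

Call a quantity \emph{negligible} if it satisfies the bound claimed for $\mathcal E$. Since $\int WL_\ve W=\int B^pW$ and $\int B^pR=-\int(\ve hB+e_0)W$, we have
$$J(W)=\frac1n\int B^{p+1}+\frac\ve2\int hB^2+\frac\ve2\int hBR+\frac12\int e_0W-I,$$
where $I=\frac1{p+1}\int\big(W^{p+1}-B^{p+1}-(p+1)B^pR\big)$.

We write the first two integrals in the coordinates $y$ and differentiate them at fixed $y$. By \eqref{cnc}, the first is $D_0+O(\mu^5)$, and it is $D_0+O(\mu^n)$ in the l.c.f.\ case. The second is $2D_1h(\xi)\mu^2+O(\mu^3)$. The remainders obey the same bounds after applying $\mu\partial_\mu$ or $\nabla_\xi$, so their contributions are negligible.

Next,
$$\partial_jI=\int(W^p-B^p-pB^{p-1}R)\,\partial_jB+\int(W^p-B^p)\,\partial_jR.$$
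Treating the region $\chi=1$ and its complement separately, as above, we get
$$|I|+|\partial_jI|\lesssim\int\rho^2\bU^{p+1}\lesssim\ve^2\mu^4+\mu^{q+2}.$$
So $I$ is negligible. The term $\ve\int hBR$ and its derivatives $\partial_j$ are controlled by
$$\ve\int\sigma_j\rho\bU^2\lesssim\ve^2\mu^4+\ve\mu^{q+\iota_j},$$
so it is negligible too. It remains to compute $\int e_0W$.

\smallskip
\textbf{The non-l.c.f.\ case.} The integral $\int e_0R$ and its derivatives $\partial_j$ are controlled by
$$\int\sigma_j\theta^2\rho\bU^2\lesssim\int_\mu^C\theta^6\Big(\frac\mu\theta\Big)^{2a+\iota_j}\frac{d\theta}\theta\lesssim\mu^{\frac92+\iota_j},$$
because $2a\ge5$. So it is negligible. We write $\int e_0B$ in the coordinates $y$, and expand $S_{g_\xi}$ to second order. By \eqref{cnc} and \eqref{e0},
$$\int e_0B=-\frac{c_n}{12n}|\Weyl(\xi)|_g^2\,\mu^4\int_{\RR^n}|y|^2U^2\,dy+O\Big(\int\theta^3\bU^2\Big).$$
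The integral over $\RR^n$ converges since $n\ge7$. The remainder is $O(\mu^{9/2})$, also after applying $\mu\partial_\mu$ or $\nabla_\xi$ at fixed $y$. This proves the lemma with $b=\frac{c_n}{24n}\big(\int|y|^2U^2\big)|\Weyl|_g^2$.

\smallskip
\textbf{The l.c.f.\ case.} By \eqref{e0}, $\mathcal H=-\mu^{-a}L_\ve^{-1}e_0$ is a smooth function of $(\mu^2,\ve,\xi,x)$, up to $\mu=\ve=0$. The distribution $L_0(\alpha_n\Lambda_\xi\chi|y|^{2-n})$ is the sum of $\lim_{\mu\to0}\mu^{-a}e_0$ and $D_2$ times the Dirac mass at $\xi$. So at $\mu=\ve=0$,
$$\mathcal H=D_2G_0(\xi,\cdot)-\alpha_n\Lambda_\xi\chi|y|^{2-n},$$
and by \eqref{mass} this function equals $D_2m(\xi)$ at $x=\xi$. Therefore
$$\int e_0W=-\mu^a\int B^p\mathcal H=-\mu^{2a}\int_{\RR^n}U^p(y)\,\Xi(\mu^2,\ve,\xi,\mu y)\,dy.$$
Here $\Xi=\chi^p\Lambda_\xi^{-1}\mathcal H$ is smooth, has compact support in its last variable, and satisfies $\Xi(0,0,\xi,0)=D_2m(\xi)$. Since $|y|U^p$ is integrable, we obtain
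$$\int e_0W=-D_2^2\,m(\xi)\,\mu^{n-2}+O\big((\mu+\ve)\mu^{n-2}\big),$$
and this expansion may be differentiated by $\mu\partial_\mu$ and $\nabla_\xi$. This proves the lemma with $b=\frac12D_2^2m$. \qed

\end{document}
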